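\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Finite $2$-groups over Pythagorean and Hilbertian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every finite $2$-group is the Galois group of a regular extension of $k(T)$, for every Pythagorean field $k$. With this we solve the Inverse Galois Problem for $2$-groups over all Hilbertian fields outside one explicit family, and in particular over every Hilbertian field whose algebraic numbers form a Galois extension of a number field. Over an arbitrary Hilbertian field, every finite $2$-group $G$ is the automorphism group of an extension of degree at most $2|G|$.
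\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the following question: {\it is every finite $2$-group a Galois group over every Hilbertian\footnote{That is, over every field satisfying Hilbert's irreducibility theorem. Our reference for these fields is \cite{FJ08}.} field?} The same is conjectured for all finite groups \cite[\S2.1.1]{DD97}. Legrand and Paran \cite{LP18}, extending work of M. Fried \cite{Fri80} and Takahashi \cite{Tak80}, proved the variant in which the extension need not be normal: every subgroup of $S_n$ is the automorphism group of an extension of degree $3\cdot n!$ of any given Hilbertian field.

Over global fields, the answer is positive by Shafarevich's theorem on solvable groups \cite[Theorem 9.6.1]{NSW08}, but the proof relies on class field theory. The usual way to reach an arbitrary Hilbertian field is to show that the group is {\it regular}\footnote{A finite group $G$ is {\it regular} over a field $k$ if there is a Galois extension $E/k(T)$ of group $G$ such that $E/k$ is regular.} over the prime field. This works for semiabelian groups, which include those of nilpotency class $2$; see \cite{Den95} and \cite[Chapter IV, \S2]{MM99}. Whether all $2$-groups are regular over $\Qq$ is open. All finite groups are regular over ample fields \cite{Pop96}, and over certain non-ample fields obtained by limit constructions \cite{Koe04, Ye26}. For classical fields such as the solvable closure of $\Qq$, however, ampleness is itself an open problem; see \cite{BSF13}.

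Recall that a field is {\it Pythagorean} if every sum of squares in it is a square. The smallest such field of characteristic zero is the Pythagorean closure $\Qq^{\rm pyth}$ of $\Qq$. It is totally real, not Hilbertian, and not known to be ample. Deschamps and Legrand \cite{DL21} showed that every finite group is the automorphism group of a finite extension of $\Qq^{\rm pyth}$, although $\Zz/4\Zz$ is not a Galois group over it. For the Hilbertian field $\Qq^{\rm pyth}(T)$, our question cannot be answered without regular realizations.\footnote{Every finite $2$-group is a quotient of a finite $2$-group all of whose quadratic characters lift to $\Zz/4\Zz$. Any realization of the latter over $\Qq^{\rm pyth}(T)$ is regular, since a constant which is a sum of two squares in this field is a square.} Our first theorem provides them:

\begin{theorem} \label{thm pyth}
Every finite $2$-group is regular over every Pythagorean field.
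\end{theorem}

Given a field $k$ of characteristic zero, let $\pi(k)$ be the index of $k^{*2}$ in the group of non-zero sums of squares of $k$.

\begin{theorem} \label{thm hilb}
Let $K$ be a Hilbertian field and $k$ the algebraic closure in $K$ of its prime field. Then every finite $2$-group is a Galois group over $K$, except possibly if
\begin{equation} \label{exc}
k \text{ has infinitely many orderings and } 1 < \pi(k) < \infty.
\end{equation}
Condition \eqref{exc} never holds if $k$ is a Galois extension of a number field.
\end{theorem}

Applying the theorem to the powers of a non-trivial group gives infinitely many realizations of it. Fields satisfying \eqref{exc} exist, for instance the fixed field in $\Qq^{\rm pyth}$ of one non-trivial automorphism, and we have not been able to treat them. Even then, we miss a Galois extension by a factor of at most $2$ in the degree:

\begin{corollary} \label{cor}
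Let $K$ be any Hilbertian field and $G$ a finite $2$-group. There is a separable extension $L/K$ with $\Aut(L/K) \cong G$ and $[L:K] \leq 2|G|$.
\end{corollary}

To prove Theorem \ref{thm pyth}, we carry over to the projective line the method which Scholz and Reichardt used over $\Qq$ for $p$-groups of odd order; see \cite[Chapter 2]{Ser92}. That method needs auxiliary primes which split in the extension already built and have prescribed residue symbols at its ramified primes. Here no Chebotarev theorem supplies them. Instead, all rational points of the line split, for a reason of real topology, and we prescribe the residue symbols by collapsing points under quadratic maps, in the spirit of Belyi's algorithm \cite{Bel79}. The new branch points are real, which would obstruct the next step, so we move them off the real line by a Chebyshev substitution.

Theorem \ref{thm hilb} rests on an alternative: either $k$ has many extensions and the group occurs over $k$, or it has few and the group is regular over $k$. The proof uses a theorem of Harpaz and Wittenberg \cite{HW20} and a Ramsey theoretic variant of Shafarevich's shrinking procedure \cite[\S9.6]{NSW08}.

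\vspace{3mm}

\noindent
{\it Notation.} The letters $T$, $U$, $V$ denote indeterminates, $p$ is a prime number, and $\Gamma_k$ is the absolute Galois group of a field $k$. Homomorphisms of profinite groups are continuous. We set $R=\Qq^{\rm pyth}$ and $C=R(\sqrt{-1})$, and we write $x \mapsto \overline{x}$ for the non-trivial automorphism of $C/R$, which we call conjugation.

\section{Preliminaries}

\subsection{The Pythagorean closure of $\Qq$}

The field $R$ is the intersection of all Pythagorean subfields of $\overline{\Qq}$. It therefore embeds in every Pythagorean field of characteristic zero. It is totally real, because the field of all totally real numbers is Pythagorean.

\begin{lemma} \label{lem R}
The field $R$ has no non-trivial totally real Galois extension of $2$-power degree. The field $C$ contains all roots of unity of $2$-power order.
\end{lemma}

\begin{proof}
Such an extension would contain a quadratic extension $R(\sqrt{a})$ with $a$ positive under every embedding $R \rightarrow \Rr$. By Artin's theorem, $a$ is a sum of squares, hence a square, which is absurd. It follows that $\cos(2\pi/2^n)$ and $\sin(2\pi/2^n)$ lie in $R$ for all $n$.
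\end{proof}

\subsection{Covers of the line}

If a finite group is regular over a field $k$, it is regular over every field containing $k$, and it is a Galois group over every Hilbertian field containing $k$ \cite[\S16.2]{FJ08}. The following known consequence of Shafarevich's theorem thus disposes of positive characteristic in both of our theorems.

\begin{lemma} \label{lem char}
Every finite $p$-group $G$ is regular over every finite field $\Ff_\ell$.
\end{lemma}

\begin{proof}
Realize $G \times G$ over $\Ff_\ell(T)$ by \cite[Theorem 9.6.1]{NSW08}. This gives two linearly disjoint Galois extensions of group $G$. They cannot both contain $\Ff_{\ell^p}$, so one of them is regular over $\Ff_\ell$.
\end{proof}

Let $G$ be a finite $2$-group and $\varphi : \Gamma_{R(T)} \rightarrow G$ a homomorphism. For $x \in \Pp^1(\overline{\Qq})$, we choose a decomposition group $D_x \subseteq \Gamma_{R(T)}$ at the closed point under $x$, and denote its inertia subgroup by $I_x$. We call $x$ a {\it branch point} of $\varphi$ if $\varphi(I_x) \neq 1$. If $\varphi$ maps $\Gamma_{\overline{\Qq}(T)}$ onto $G$, then $G$ is regular over $R$. Given a central subgroup $Z$ of order $2$ in $G$ and $F \in R(T)^*$, we let $\chi_F : \Gamma_{R(T)} \rightarrow Z$ be the character attached to $\sqrt{F}$. Then $\varphi\chi_F$ is again a homomorphism.

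\begin{lemma} \label{lem real}
Assume that all finite branch points of $\varphi$ lie in $C \setminus R$.

\noindent
{\rm (1)} If $\varphi(D_\infty)=1$, then $\varphi(D_t)=1$ for every $t \in R$.

\noindent
{\rm (2)} For $Z$ as above, $\varphi\chi_T$ is non-trivial on $D_\infty$.
\end{lemma}

\begin{proof}
Fix an embedding $\sigma : R \rightarrow \Rr$. Through $\sigma$, the homomorphism $\varphi$ defines a $G$-cover of $\Pp^1_\Rr$, possibly disconnected, with no branch point in $\Rr$. Complex conjugation on the fiber above $t \in \Rr$ defines a conjugacy class $\kappa_\sigma(t)$ of $G$. This class is locally constant in $t$, hence constant.

In case (1), $\kappa_\sigma(t)$ is trivial for $t$ close to $\infty$, hence for all $t$. As this holds for all $\sigma$, the residue extension at any $t \in R$ is totally real, and Lemma \ref{lem R} shows that it is trivial.

If (2) failed, $\kappa_\sigma(t)$ would be trivial for $t \gg 0$ and would be the generator of $Z$ for $t \ll 0$.
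\end{proof}

\subsection{An interpolation result}

The next proposition is our substitute for Chebotarev's theorem.

\begin{proposition} \label{prop interp}
Let $W \subset \Pp^1(C)$ be a non-empty finite set stable under conjugation, and let $\eta \in C \setminus (R \cup W)$. For every $c \in C^*$, there is $f \in R(U)^*$, all of whose zeros and poles lie in $\Pp^1(R)$, such that $f(\eta)=c$ and $f=1$ on $W$.
\end{proposition}

\begin{proof}
Let $\Phi \in R(U)$ be a composite of rational functions of degree $1$ or $2$ defined over $R$. Call $w \in \Pp^1(R)$ a {\it split value} of $\Phi$ if $\Phi^{-1}(w)$ consists of $\deg \Phi$ distinct points of $\Pp^1(R)$. We first prove:

\vspace{1mm}

\noindent
$(*)$ {\it If $w \in R$ is a split value of $\Phi$, there is $\epsilon>0$ such that every $a \in R$ with $|\sigma(a-w)|<\epsilon$ for all $\sigma : R \rightarrow \Rr$ is a split value of $\Phi$.}

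\vspace{1mm}

\noindent
There are only finitely many pairs $(\sigma\Phi,\sigma w)$. For each of them, the fiber consists of $\deg \Phi$ distinct real points, and this persists for real values close to $\sigma w$. So, if $\epsilon$ is small, $\Phi^{-1}(a)$ consists of $\deg \Phi$ distinct totally real points. The field generated by any of them is obtained from $R$ by successive extensions of degree at most $2$. By Lemma \ref{lem R}, it equals $R$, whence $(*)$.

Now consider the composites $\Phi$ which have a split value and satisfy
$$\Phi(\eta) \notin \Pp^1(R) \cup \Phi(W).$$
The function $U$ is one of them, and these conditions are preserved under composition on the left with ${\rm PGL}_2(R)$. Choose such a $\Phi$ with $|\Phi(W)|$ minimal. We claim that $|\Phi(W)|=1$.

Suppose not. We may assume that $\infty \notin \Phi(W)$ and that $\Phi$ has a split value $w \in R$. Set $B=\Phi(\eta)$. As $\Phi(W)$ is stable under conjugation, it contains the two roots of a separable quadratic polynomial $q \in R[U]$. For each $B' \in \Phi(W) \cup \{\overline{B}\}$, the expression
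$$q(B)(B'-a)(B'-b)-q(B')(B-a)(B-b)$$
is a non-zero polynomial in $(a,b)$, as one sees by setting $a=B$. By $(*)$, there are infinitely many split values. We may thus choose distinct split values $a,b \in R \setminus \Phi(W)$ at which none of these polynomials vanishes. Set
$$\phi(U)=\frac{q(U)}{(U-a)(U-b)}.$$
Then $\infty$ is a split value of $\phi \circ \Phi$. Moreover, $\phi(B)$ is different from its conjugate $\phi(\overline{B})$ and is not in $\phi(\Phi(W))$. Since $\phi$ identifies the two roots of $q$, this contradicts the minimality of $|\Phi(W)|$, and the claim holds.

The unique point of $\Phi(W)$ is fixed by conjugation, so we may now normalize $\Phi$ by $\Phi(W)=\{\infty\}$. Set again $B=\Phi(\eta) \in C \setminus R$. The elements $c$ for which the proposition holds form a subgroup $H$ of $C^*$. If $a,b \in R$ are split values, the function $(\Phi-a)/(\Phi-b)$ shows that $(B-a)/(B-b) \in H$. Fix two distinct split values $a_0,b_0 \in R$. Then $c_0=(B-a_0)/(B-b_0)$ is not in $R$.

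For $c \in C \setminus R$, the equation $B-a=c(B-b)$ has a unique solution $(a,b) \in R^2$, because $(1,c)$ is a basis of $C/R$. This solution is given by rational functions of the real and imaginary parts of $B$ and $c$, whose denominator is the imaginary part of $c$. Therefore, if $c$ is close enough to $c_0$ under all embeddings $C \rightarrow \Cc$, then $(a,b)$ is close to $(a_0,b_0)$ under all embeddings, and $c \in H$ by $(*)$. Hence there is $\delta>0$ such that $H$ contains every $c$ with $|\sigma(c)-1|<\delta$ for all $\sigma : C \rightarrow \Cc$.

Finally, let $E \subset C$ be a number field containing $\sqrt{-1}$. Then $E^*$ is a dense subgroup of the connected group $(E \otimes_\Qq \Rr)^*$, so it is generated by its intersection with any neighborhood of $1$. Thus $E^* \subseteq H$, and $H=C^*$.
\end{proof}

\subsection{A group theoretic result}

The following shrinking statement is needed only in \S4.

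\begin{proposition} \label{prop ramsey}
Given a finite $p$-group $G$ and $r \geq 1$, there is an integer $m$ with the following property. Let $\mathcal{F}$ be the free pro-$p$ group on $x_1,\dots,x_m$, and let $w_{j,l} \in \mathcal{F}$ for $0 \leq j \leq m$ and $1 \leq l \leq r$. Then there is an epimorphism $\alpha : \mathcal{F} \rightarrow G$ such that, for every $l$, one has $\alpha(w_{0,l})=1$ and $\alpha(w_{j,l})$ commutes with $\alpha(x_j)$ for all $j \geq 1$.
\end{proposition}

\begin{proof}
Let $g_1,\dots,g_d$ generate $G$. The augmentation ideal $J$ of $\Ff_p[G]$ satisfies $J^{c+1}=0$ for some $c \geq 1$. Let $q>c$ be a power of $p$. For $w \in \mathcal{F}$, let $\mu_w(i_1,\dots,i_s)$ be the coefficient of $X_{i_1} \cdots X_{i_s}$ in the Magnus expansion of $w$, which is obtained by sending $x_i$ to $1+X_i$ in $\Ff_p\langle\langle X_1,\dots,X_m \rangle\rangle$. For every homomorphism $\alpha : \mathcal{F} \rightarrow G$, the identity
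\begin{equation} \label{magnus}
\alpha(w)=1+\sum_{s=1}^{c} \ \sum_{i_1,\dots,i_s} \mu_w(i_1,\dots,i_s)\,(\alpha(x_{i_1})-1) \cdots (\alpha(x_{i_s})-1)
\end{equation}
holds in $\Ff_p[G]$.

Color each subset $\{a_1<\dots<a_n\}$ of $\{1,\dots,m\}$ with $n \leq c+1$ by the function
$$(\nu,l,\nu_1,\dots,\nu_s) \longmapsto \mu_{w_{a_\nu,l}}(a_{\nu_1},\dots,a_{\nu_s}),$$
where $s \leq c$, $0 \leq \nu \leq n$, $1 \leq \nu_i \leq n$, and $a_0=0$. The number of colors is bounded independently of $m$. By Ramsey's theorem, if $m$ is large, there is a set $A$ of $dq$ indices on whose subsets the color depends only on the cardinality. Cut $A$ into consecutive blocks $A_1<\dots<A_d$ of size $q$. Set $\alpha(x_i)=g_\rho$ for $i \in A_\rho$ and $\alpha(x_i)=1$ for $i \notin A$. Then $\alpha$ is onto, and only sequences with entries in $A$ contribute to \eqref{magnus}.

There is nothing to check for the indices $j \geq 1$ outside $A$. Let $j \in A_\rho$, or else let $j=\rho=0$ and $A_0=\emptyset$. Call two sequences in $A$ of the same length $s \leq c$ equivalent if their entries are in the same relative order, corresponding entries lie in the same block, and the entries in $A_\rho$ coincide. By the choice of $A$, equivalent sequences contribute equal terms to \eqref{magnus} for $w=w_{j,l}$. If a sequence has $n_\tau$ distinct entries in $A_\tau$ for each $\tau$, its class has
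$$\prod_{\tau \neq \rho} \binom{q}{n_\tau}$$
elements. As $n_\tau<q$, this number is divisible by $p$ unless all entries lie in $A_\rho$. Hence $\alpha(w_{0,l})=1$, and $\alpha(w_{j,l})$ is a polynomial in $g_\rho=\alpha(x_j)$ for $j \in A_\rho$.
\end{proof}

\section{Proof of Theorem \ref{thm pyth}}

By Lemma \ref{lem char}, only the field $R$ has to be considered. For a power $M$ of $2$, set
$$\mathcal{A}_M=\{z^M+z^{-M} : z \in C^*\}.$$
A homomorphism $\varphi$ from $\Gamma_{R(T)}$ to a finite $2$-group $G$ is a {\it Scholz homomorphism of level $M$} if the following four conditions hold:

\vspace{1mm}

\noindent
(a) $\varphi$ maps $\Gamma_{\overline{\Qq}(T)}$ onto $G$,

\noindent
(b) $\varphi(D_\infty)=1$,

\noindent
(c) all branch points of $\varphi$ lie in $\mathcal{A}_M \setminus R$,

\noindent
(d) $\varphi(D_x)=\varphi(I_x)$ for every branch point $x$.

\vspace{1mm}

\noindent
The trivial group admits a Scholz homomorphism of every level. Starting at level $|G|$ and climbing along a central series of $G$, we see that the theorem follows from the next statement.

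\begin{proposition} \label{prop step}
Let $G$ be a finite $2$-group, $Z$ a central subgroup of order $2$, and $M \geq 2$ a power of $2$. If $G/Z$ admits a Scholz homomorphism of level $M$, then $G$ admits one of level $M/2$.
\end{proposition}

\begin{proof}
Let $\varphi : \Gamma_{R(T)} \rightarrow G/Z$ be a Scholz homomorphism of level $M$. Its branch points come in conjugate pairs. Let $S$ consist of one point from each pair.

We begin by lifting $\varphi$ without creating ramification.

\begin{lemma} \label{lem lift}
There is a lift $\psi : \Gamma_{R(T)} \rightarrow G$ of $\varphi$ which has the same branch points as $\varphi$ and satisfies $\psi(D_\infty)=1$.
\end{lemma}

\begin{proof}
The obstruction to lifting $\varphi$ is a class $\omega$ in $H^2(\Gamma_{R(T)},Z)=\Br(R(T))[2]$. It is unramified away from the branch points. For $x \in S$, the group $D_x$ is the absolute Galois group of $C((T-x))$, and $\varphi(D_x)$ is cyclic by (d). By Lemma \ref{lem R} and Kummer theory, the restriction of $\varphi$ to $D_x$ factors through $\Zz_2$, so it lifts to $G$. Thus $\omega$ is unramified everywhere. By Faddeev's exact sequence \cite[\S6.4]{GS06}, it comes from $\Br(R)$. This group injects into $\Br(R((1/T)))$, where $\omega$ vanishes by (b). Hence $\varphi$ has a lift $\psi$.

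If $x$ is a finite branch point of $\psi$ but not of $\varphi$, then $\psi(I_x)=Z$. Multiplying $\psi$ by $\chi_P$, where $P$ is the minimal polynomial of $x$ over $R$, removes this ramification and changes the inertia at no other finite closed point. So we may assume that $\psi$ and $\varphi$ have the same finite branch points. By (b), the restriction of $\psi$ to $D_\infty$ takes values in $Z$, so it agrees with $\chi_u$ or $\chi_{uT}$ for some $u \in R^*$. Replacing $\psi$ by $\psi\chi_u$, we may assume $u=1$. The second case is then excluded by Lemma \ref{lem real}(2).
\end{proof}

The lift $\psi$ need not satisfy (d). To each $x \in S$ we attach an element $c_x \in C^*$ measuring the failure. By (d) for $\varphi$, one has $\psi(D_x) \subseteq \psi(I_x)Z$. If $Z \subseteq \psi(I_x)$, set $c_x=1$. Otherwise, $\psi(I_x)Z=\psi(I_x) \times Z$, and the second component of $\psi|_{D_x}$ is an unramified character. It is attached to $\sqrt{c_x}$ for some $c_x \in C^*$. In both cases, for $F \in R(T)^*$ with neither a zero nor a pole at $x$, we have
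\begin{equation} \label{twist}
F(x) \in c_x\,C^{*2} \ \Longrightarrow \ (\psi\chi_F)(D_x)=(\psi\chi_F)(I_x).
\end{equation}

Next, we look for such an $F$ whose zeros and poles are harmless. Set
$$\theta(U)=-(U^M+U^{-M}) \quad \text{and} \quad \mathcal{N}_M=\theta(R \setminus \{0,1,-1\}).$$
As $C$ contains an $M$-th root of $-1$, one has $\theta(C^*)=\mathcal{A}_M$. In particular, $\mathcal{N}_M \subset \mathcal{A}_M \cap R$. As $M$ is even, every element of $\mathcal{N}_M$ is less than $-2$ under every embedding $R \rightarrow \Rr$.

\begin{lemma} \label{lem F}
There is $F \in R(T)^*$ such that

\noindent
{\rm (1)} $F(\infty)=1$ and all zeros and poles of $F$ lie in $\mathcal{N}_M$,

\noindent
{\rm (2)} $F$ has at least one simple zero,

\noindent
{\rm (3)} $F(x) \in c_x\,C^{*2}$ for every $x \in S$.
\end{lemma}

\begin{proof}
Let $x \in S$ and write $x=\theta(y)$ with $y \in C^*$. The set $\theta^{-1}(x)$ consists of the roots $\zeta y^{\pm 1}$, with $\zeta^M=1$, of the polynomial $U^{2M}+xU^M+1$. They lie in $C$ by Lemma \ref{lem R}. Since $x \notin R$, they are $2M$ distinct elements, none of which is in $R$. For $r \in R^*$, we get
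$$x-\theta(r)=r^{-M}\prod_{\eta \in \theta^{-1}(x)}(\eta-r),$$
and $r^{-M}$ is a square. Given $f=\prod_r (U-r)^{e_r}$ with $r \in R \setminus \{0,1,-1\}$ and $\sum_r e_r=0$, set $f^\theta=\prod_r (T-\theta(r))^{e_r}$. Then $f^\theta$ satisfies (1), and
\begin{equation} \label{norm}
f^\theta(x) \equiv \prod_{\eta \in \theta^{-1}(x)} f(\eta) \pmod{C^{*2}}.
\end{equation}

Set $F_0=(T-\theta(2))/(T-\theta(3))$. For each $x \in S$, choose $\eta_x \in \theta^{-1}(x)$, and let $W_x$ be the complement of $\{\eta_x,\overline{\eta_x}\}$ in
$$\theta^{-1}(S \cup \overline{S}) \cup \{0,\infty,\pm 1,\pm 2,\pm 1/2\}.$$
Proposition \ref{prop interp} provides $f_x \in R(U)^*$, with all zeros and poles in $\Pp^1(R)$, such that $f_x(\eta_x)=c_x/F_0(x)$ and $f_x=1$ on $W_x$. In particular, $f_x$ has the form considered above. Since $\overline{x} \notin S$, congruence \eqref{norm} shows that, modulo squares, $f_x^\theta$ takes the value $c_x/F_0(x)$ at $x$ and the value $1$ at the other points of $S$. Moreover, $\theta(2)$ is neither a zero nor a pole of $f_x^\theta$, because its preimages in $R$ are $\pm 2$ and $\pm 1/2$. So $F=F_0\prod_{x \in S} f_x^\theta$ has the three required properties.
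\end{proof}

Set $\psi'=\psi\chi_F$. As $F(\infty)=1$, it satisfies (b). Its branch points are those of $\varphi$, where (d) holds by \eqref{twist}, together with the points $t \in \mathcal{N}_M$ at which $F$ has odd order. For such a point $t$, Lemma \ref{lem real}(1) gives $\varphi(D_t)=1$, whence
$$\psi'(D_t)=\psi'(I_t)=Z.$$
So $\psi'$ satisfies (d). There is at least one such $t$, so the group $\psi'(\Gamma_{\overline{\Qq}(T)})$ contains $Z$. As it also maps onto $G/Z$, condition (a) holds.

It remains to move the new branch points out of $R$. Set $T=V^2-2$, and let $\psi''$ be the restriction of $\psi'$ to $\Gamma_{R(V)}$. We check that $\psi''$ is a Scholz homomorphism of level $M/2$, with respect to the variable $V$.

The extension $\overline{\Qq}(V)/\overline{\Qq}(T)$ is totally ramified at $\infty$, where $\psi'$ is unramified. So (a) is preserved, and (b) clearly is. The only other ramified point of this extension is $-2$, which is not a branch point of $\psi'$. Hence the branch points of $\psi''$ are the solutions $v$ of $v^2-2=t$, where $t$ runs over the branch points of $\psi'$. At these points the inertia groups are unchanged and the decomposition groups can only shrink, which gives (d).

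Finally, each such $t$ can be written $t=z^M+z^{-M}$ with $z \in C^*$, and then
$$v=\pm(z^{M/2}+z^{-M/2}) \in \mathcal{A}_{M/2}.$$
If $t \notin R$, then $v \notin R$. If $t \in \mathcal{N}_M$, then $v^2=t+2$ is totally negative, and again $v \notin R$. This is (c).
\end{proof}

\section{Proof of Theorem \ref{thm hilb}}

We need two further propositions, the first for fields with few $p$-extensions and the second for fields with many. They hold for every prime $p$.

\subsection{Fields with few extensions}

\begin{proposition} \label{prop few}
Let $k$ be a field of characteristic zero such that $k(\mu_p)^*/k(\mu_p)^{*p}$ is finite. Then every finite $p$-group $G$ is regular over $k$.
\end{proposition}

\begin{proof}
We may assume $G \neq 1$. Let $e$ be the exponent of $G$, and set $k_1=k(\mu_e)$ and $\Delta=\Gal(k_1/k)$. Let $L$ be the maximal pro-$p$ extension of $k(\mu_p)$. It contains $k_1$ and is Galois over $k$. By Kummer theory, $\Gal(L/k)$ is topologically generated by a finite non-empty set $\Sigma$. Let $m$ be the integer of Proposition \ref{prop ramsey} for $G$ and $r=|\Sigma|\,|\Delta|$.

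Choose non-zero primitive elements $a_1,\dots,a_m$ of $k_1/k$ lying in distinct $\Delta$-orbits. Let $X$ be the complement of these orbits in the affine line over $k$, and $\Pi$ the maximal pro-$p$ quotient of $\pi_1(X_{\overline{k}},0)$. By Riemann's existence theorem, $\Pi$ is a free pro-$p$ group, with a basis consisting of one inertia generator at each point $\delta(a_j)$. Let $y_j$ be the generator at $a_j$. The rational point $0$ defines an action of $\Gamma_k$ on $\Pi$ and an epimorphism $\pi_1(X,0) \rightarrow \Pi \rtimes \Gamma_k$. An element $\tau \in \Gamma_k$ sends the generator at a point $a$ to a conjugate of the $u$-th power of the generator at $\tau(a)$, where $u \in \Zz_p^*$ is the value at $\tau$ of the cyclotomic character; see \cite[Chapter I, \S2]{MM99}.

In particular, $\Gamma_{k_1}$ acts trivially on the Frattini quotient of $\Pi$. The automorphisms of $\Pi$ with this property form a pro-$p$ group. So $\Gamma_k$ acts on $\Pi$ through $\Gal(L/k)$.

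Lift each $\delta \in \Delta$ to $\tau_\delta \in \Gal(L/k)$ and set $y_{j,\delta}=\tau_\delta(y_j)$. These elements form a basis of the Frattini quotient of $\Pi$, hence a basis of $\Pi$. Define an epimorphism $\beta : \Pi \rightarrow \mathcal{F}$ by $\beta(y_{j,\delta})=x_j$. Given $\sigma \in \Sigma$ and $\delta \in \Delta$, write $\sigma\tau_\delta=\tau_{\delta'}\tau'$ with $\delta' \in \Delta$ and $\tau' \in \Gal(L/k_1)$. As $\tau'$ fixes $a_j$ and $\mu_e$, we get
$$\sigma(y_{j,\delta})=v_{j,\sigma,\delta}\; y_{j,\delta'}^{\,u}\; v_{j,\sigma,\delta}^{-1}$$
for some $v_{j,\sigma,\delta} \in \Pi$ and some $u \equiv 1 \pmod e$. By Proposition \ref{prop ramsey}, there is an epimorphism $\alpha : \mathcal{F} \rightarrow G$ such that $\alpha\beta(v_{j,\sigma,\delta})$ commutes with $\alpha(x_j)$ for all $j,\sigma,\delta$. Then
$$\alpha\beta(\sigma(y_{j,\delta}))=\alpha(x_j)=\alpha\beta(y_{j,\delta}).$$
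Thus $\alpha\beta$ is invariant under $\Sigma$, hence under $\Gamma_k$. It therefore extends to a homomorphism $\Pi \rtimes \Gamma_k \rightarrow G$ which is trivial on $\Gamma_k$. This defines a geometrically connected $G$-cover of $X$.
\end{proof}

\subsection{Fields with many extensions}

For an algebraic extension $k$ of $\Qq$, let $\Lambda_k$ be the Galois group of the maximal pro-$p$ extension of $k$ in which all real places split completely. If $p=2$, the group $H^1(\Lambda_k,\Ff_2)$ consists of the totally positive square classes of $k$, so it has $\pi(k)$ elements.

\begin{proposition} \label{prop many}
Let $k$ be an algebraic extension of $\Qq$ such that $H^1(\Lambda_k,\Ff_p)$ is infinite. Then every finite $p$-group $G$ is a Galois group over $k$.
\end{proposition}

\begin{proof}
Call a place $v$ of $k$ above a prime number $\ell$ {\it shallow} if the power of $p$ dividing $[E_v:\Qq_\ell]$ remains bounded as $E$ runs over the number fields contained in $k$. The two lemmas below cover all cases.

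\begin{lemma}
If $k$ has infinitely many shallow places, then $G$ is a Galois group over $k$.
\end{lemma}

\begin{proof}
Embed $G$ in some ${\rm SL}_n(\Qq)$, and let $X$ be a smooth compactification over $\Qq$ of $Y={\rm SL}_n/G$. The theorem of Harpaz and Wittenberg \cite[Th\'eor\`eme B]{HW20} asserts that, for every number field $E$, the set $X(E)$ is dense in the set of adelic points of $X_E$ which are orthogonal to $\Br(X_E)$ for the Brauer--Manin pairing.

As $X$ is unirational, $\Br(X_{\overline{\Qq}})$ is finite, and $\Pic(X_{\overline{\Qq}})$ is a lattice on which $\Gamma_\Qq$ acts through a finite group. The kernel of $\Br(X_E)/\Br(E) \rightarrow \Br(X_{\overline{\Qq}})$ embeds in $H^1(\Gamma_E,\Pic(X_{\overline{\Qq}}))$, a finite group which depends only on the image of $\Gamma_E$ in that finite group. So $|\Br(X_E)/\Br(E)|$ is bounded by an integer $N$ independent of $E$.

Through the torsor ${\rm SL}_n \rightarrow Y$, a point of $Y$ over a field $E$ defines a homomorphism $\Gamma_E \rightarrow G$, up to conjugation. Every homomorphism arises in this way, because $H^1(E,{\rm SL}_n)$ is trivial. Over a local field, the homomorphism is a locally constant function of the point.

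Let $g_1,\dots,g_d$ generate $G$. Choose distinct shallow places $v_{\rho,j}$, for $1 \leq \rho \leq d$ and $1 \leq j \leq N$. Choose a number field $E \subseteq k$ on which they remain distinct, and so large that, at each of them, $[E'_v:E_v]$ is prime to $p$ for all number fields $E \subseteq E' \subseteq k$. For $v=v_{\rho,j}$, let $y_{\rho,j} \in Y(E_v)$ define the unramified homomorphism which sends the Frobenius to $g_\rho$. Fix $y_0 \in Y(\Qq)$. Then
$$b \longmapsto {\rm inv}_v\big(b(y_{\rho,j})-b(y_0)\big)$$
is a character of $\Br(X_E)/\Br(E)$. Any $N$ elements of an abelian group of order at most $N$ have a non-empty subfamily with sum zero. So, for each $\rho$, these characters add up to zero over some non-empty set $J_\rho$ of indices $j$.

The adelic point equal to $y_{\rho,j}$ at $v_{\rho,j}$ for $j \in J_\rho$, and to $y_0$ elsewhere, is therefore orthogonal to $\Br(X_E)$. A rational point close enough to it lies in $Y(E)$. It defines a homomorphism $\varphi : \Gamma_E \rightarrow G$ which maps a decomposition group at $v_{\rho,j}$ onto a conjugate of $\langle g_\rho \rangle$, for $j \in J_\rho$. By the choice of $E$, the same holds for the decomposition group in $\Gamma_k$. So $\varphi(\Gamma_k)$ contains a conjugate of each $g_\rho$. Since $G$ is a $p$-group, $\varphi(\Gamma_k)=G$.
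\end{proof}

\begin{lemma}
If $k$ has a finite number $n$ of shallow places, then $G$ is a quotient of $\Lambda_k$.
\end{lemma}

\begin{proof}
All cohomology groups below have coefficients in $\Ff_p$. We show that $\dim H^2(\Lambda_k) \leq n$.

Let $\Gamma$ be the maximal pro-$p$ quotient of $\Gamma_k$. Then $\Lambda_k=\Gamma/N$, where $N$ is generated by the images of the complex conjugations; so $N=1$ if $p$ is odd. If $p=2$, a $\Gamma$-invariant character of $N$ is determined by a locally constant function on the profinite set of real places of $k$. By weak approximation in a large number field inside $k$, this function gives the signs of some $a \in k^*$. Hence $H^1(\Gamma) \rightarrow H^1(N)^\Gamma$ is onto in all cases. By the five-term exact sequence, the inflation maps
$$H^2(\Lambda_k) \longrightarrow H^2(\Gamma) \longrightarrow H^2(\Gamma_k)$$
are injective. The image of $H^2(\Lambda_k)$ consists of classes which vanish at all real places.

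For a finite place $v$ of a number field $E$, the group $H^2(\Gamma_{E_v})$ has order at most $p$, and it dies in every extension of $E_v$ of degree divisible by $p$. Passing to the limit, the local $H^2$ at a finite place of $k$ has order at most $p$, and it is zero unless the place is shallow.

It thus suffices to see that a class in $H^2(\Gamma_k)$ which vanishes at all places is zero. Such a class comes from a number field $E \subseteq k$, over which it is locally trivial outside finitely many places. The places of $k$ above those form a compact set. So the class becomes locally trivial everywhere over some number field $E \subseteq E' \subseteq k$. It is then zero, by the Albert--Brauer--Hasse--Noether theorem for $E'(\mu_p)$. This proves the bound.

Consequently, $\Lambda_k$ is the quotient of a free pro-$p$ group of infinite rank by at most $n$ relations \cite[\S3.9]{NSW08}. Sending all but $m$ of the generators to $1$, we see that, for every $m$, the group $\Lambda_k$ maps onto a pro-$p$ group presented by $m$ generators and $n$ relations. For $m$ large, the latter maps onto $G$, by Proposition \ref{prop ramsey} with the relations as the elements $w_{0,l}$.
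\end{proof}

This completes the proof of Proposition \ref{prop many}.
\end{proof}

\subsection{Conclusion}

Let $K$ and $k$ be as in Theorem \ref{thm hilb}, take $p=2$, and let $G$ be a finite $2$-group. By Lemma \ref{lem char}, we may assume that $K$ has characteristic zero. If \eqref{exc} fails, one of the following three cases occurs.

\vspace{1mm}

\noindent
(1) $\pi(k)=\infty$. By Proposition \ref{prop many}, $G$ is a Galois group over $k$. As $k$ is algebraically closed in $K$, it is a Galois group over $K$.

\noindent
(2) $\pi(k)=1$. Then $k$ is Pythagorean, and $G$ is regular over $k$ by Theorem \ref{thm pyth}.

\noindent
(3) $\pi(k)<\infty$ and $k$ has finitely many orderings. Then $k^*/k^{*2}$ is finite, and $G$ is regular over $k$ by Proposition \ref{prop few}.

\vspace{1mm}

\noindent
In cases (2) and (3), $G$ is a Galois group over $K$ because $K$ is Hilbertian.

For the last assertion, suppose that $k$ is Galois over a number field and that $1<\pi(k)<\infty$. Then $\Lambda_k$ is finitely generated and has an open subgroup of index $2$, which is finitely generated too. Let $k'$ be its fixed field. For $x \in k'$, the field $k'(\sqrt{1+x^2})$ lies in the extension defining $\Lambda_k$. So only finitely many fields arise in this way. But $k'$ is Hilbertian by Weissauer's theorem \cite[Theorem 13.9.1]{FJ08}, being a proper finite extension of a Galois extension of a number field. Hence infinitely many such fields arise, a contradiction. \qed

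\begin{remark}
For odd $p$, Propositions \ref{prop few} and \ref{prop many} show in the same way that all finite $p$-groups are Galois groups over $K$ if $k$ contains $\mu_p$ or has infinitely many cyclic extensions of degree $p$. We have no analogue of Theorem \ref{thm pyth} over the maximal pro-$p$ extension of $\Qq$.
\end{remark}

\section{Proof of Corollary \ref{cor}}

By Theorem \ref{thm hilb}, we may assume that $G \neq 1$, that $K$ has characteristic zero, and that $K'=K(\sqrt{-1})$ is different from $K$. The field $K'$ is Hilbertian and its field of algebraic numbers has no ordering. So Theorem \ref{thm hilb} gives a Galois extension $L/K'$ of group $G$. The group $\Aut(L/K)$ contains $G$ and its order divides $[L:K]=2|G|$. We are therefore done unless $L/K$ is Galois, which we now assume.

As $K$ is Hilbertian, there is $x \in K$ such that $x^2+1$ is not a square in $L$ \cite[Corollary 12.2.3]{FJ08}. Then the conjugates $x \pm \sqrt{-1}$ lie in distinct square classes of $L$. Hence the field
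$$L_1=L\Big(\sqrt{x+\sqrt{-1}}\,\Big)$$
is not Galois over $K$. In particular, $L_1 \neq L$ and $\Gal(L_1/K') \cong G \times \{\pm 1\}$. Let $z \in G$ be central of order $2$, and let $L'$ be the fixed field of $(z,-1)$. Then $\Gal(L'/K') \cong G$. Since $LL'=L_1$, the extension $L'/K$ is not Galois. Hence $\Aut(L'/K) \cong G$ and $[L':K]=2|G|$. \qed

\end{document}
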